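\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Queens in general position}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every sufficiently large $n$ one can place $n$ mutually non-attacking queens on an $n\times n$ board with no three on a straight line, and that there are at least
\[ n^{(1-3/\pi^2-o(1))n} \]
ways of doing so. This solves, for all large boards, a problem posed by Dudeney for the ordinary chessboard. The proof combines a reweighted random sweep of the board with an absorber, and rests on the inequality $6/\pi^2<1$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

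\section{Introduction}

Let $Q(n)$ be the number of $n$-element subsets of $[n]^2$ with no two points in a common row, column or diagonal, and let $Q^*(n)$ be the number of these that also have no three points collinear. Pauls showed in 1874 that $Q(n)>0$ for all $n\ge4$; see \cite{BS}. Luria and Simkin \cite{LS}, and independently Bowtell and Keevash \cite{BK}, proved that
\[ Q(n)\ge \big((1-o(1))ne^{-3}\big)^n, \]
and Simkin \cite{Sim} then obtained
\[ Q(n)=\big((1+o(1))ne^{-\alpha}\big)^n \]
for a constant $\alpha\approx1.94$.

The problem of finding a configuration counted by $Q^*(8)$ is in Dudeney's book of 1917 \cite[Problem 300]{Dud}. To our knowledge, it has not been shown that $Q^*(n)>0$ even for infinitely many $n$. We prove that this holds for all but finitely many.

\begin{thm}[Queens in general position]\label{main}
We have $Q^*(n)>0$ for all sufficiently large $n$. Moreover,
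\[ Q^*(n)\ge n^{(1-3/\pi^2-o(1))n}. \]
\end{thm}

The queens may also be allowed to move in any fixed finite set of further directions. Define the \emph{height} of a line with primitive direction vector $(v_1,v_2)\in\mathbb Z^2$ to be $\max(|v_1|,|v_2|)$. Theorem \ref{main} is the case $H=1$ of the following result.

\begin{thm}[Arbitrary sets of moves]\label{riders}
Fix $H\ge1$. There are at least $n^{(1-3/\pi^2-o(1))n}$ subsets of $[n]^2$ of size $n$ with no three points collinear and no two points on a line of height at most $H$.
\end{thm}

The proof is effective, but we have not computed how large $n$ must be. We do not prove a matching upper bound for $Q^*(n)$.

\subsection{Historical background}

Let $D(n)$ be the largest size of a subset of $[n]^2$ with no three points collinear. Its determination is the no-three-in-line problem, also due to Dudeney \cite[Problem 317]{Dud}. Trivially $D(n)\le2n$. Erd\H{o}s (see \cite{Roth}) used a parabola modulo a prime to show that $D(n)\ge(1-o(1))n$, and Hall, Jackson, Sudbery and Wild \cite{HJSW} used a hyperbola to reach $(3/2-o(1))n$. These sets are not queen configurations. For example, the hyperbola $xy\equiv1 \pmod p$ has one point in each row and column of $[p-1]^2$, but its points $(x,y)$ and $(y,x)$ attack one another.

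Very recently Prellberg \cite{Pre} gave a computer-assisted proof that $D(n)\ge(1.5050371-o(1))n$. He sweeps the grid with a random procedure, along a quadratic front taken from earlier work. We do not improve that bound. Our difficulty is a different one, since no row or column may be left empty.

When lines may contain $k\ge3$ points, the trivial bound $kn$ is attained exactly for large $n$. This is a theorem of Ghosal, Goenka, Grebennikov, Keevash, Kwan and Pham \cite{GGG}, following work of Kov\'acs, Nagy and Szab\'o \cite{KNS} and of Grebennikov and Kwan \cite{GrK}. Triples are harder to exclude because there are more of them. Guy and Kelly \cite{GK} showed that $[n]^2$ contains $\frac3{\pi^2}n^4\log n+O(n^4)$ collinear triples, so a random set of $n$ points contains on average about $\frac3{\pi^2}n\log n$ of them. Their heuristic, which treats these triples as independent, suggests the exponent $1-3/\pi^2$ in Theorem \ref{main}.

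\subsection{Method of proof}

We fill the columns from left to right. Each point carries a weight, initially about $1/n$, and in each column we choose one point with probability proportional to its weight. Points which have become unusable then receive weight zero. Every other weight is divided by the probability that the point would survive the step, so that each weight is a martingale.

This kind of reweighting is familiar from the semi-random method. It appears in Johansson's work on colouring \cite{Joh}, in the online edge colouring algorithm of Blikstad, Svensson, Vintan and Wajc \cite{BSVW}, and in the covering theorem of Ford, Green, Konyagin, Maynard and Tao \cite{FGKMT}. As in the last of these, we control the process through the joint survival of small sets of points. A one-pass sweep analysed by a product estimate also underlies \cite{Pre}, and deterministic column-by-column rules were studied experimentally by Nagy, Nagy and Woodroofe \cite{NNW}. No theorem from these papers is used below.

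The sweep leaves $m=o(n)$ rows uncovered. We cover each of them using one of $2m$ columns kept in reserve. A small set of points, chosen at the outset from a robustly matchable graph of Montgomery \cite{Mon}, then covers whichever $m$ reserved columns are left. The logical structure is as follows, where each theorem is labelled with the sections containing its proof.
\[
\underset{\S\ref{sec:absorber}}{\text{Theorem \ref{absorber}}}\ \text{ and }\
\underset{\S\S\ref{sec:sweep},\,\ref{sec:proof}}{\text{Theorem \ref{cover}}}
\ \Longrightarrow\ \underset{\S\ref{sec:reduce}}{\text{Theorem \ref{riders}}}
\ \Longrightarrow\ \text{Theorem \ref{main}}.
\]
The only arithmetic input is Lemma \ref{lattice}, which is proved in Section \ref{sec:lattice}.

\section{Notational conventions}

We fix $0<\eta\le1/200$ and an integer $H\ge60/\eta^2$, and let $n\to\infty$. Implied constants and rates of decay may depend on $\eta$ and $H$, and on nothing else. Put
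\[ m:=\lfloor n^{1-\eta}\rfloor,\qquad L:=\exp(10\log n/\log\log n)=n^{o(1)}. \]

A \emph{point} is an element of $[n]^2$, and $x(z)$ is the column of the point $z$. A \emph{line} is a straight line containing at least two points, and is identified with the set of points on it. There are at most $n^4$ lines. We write $zz'$ for the line through distinct points $z,z'$, and $h(\ell)$ for the height of a line $\ell$. A line through $z$ contains at most $n/h(\ell)$ other points. A line is \emph{short} if its height is at most $H$, and \emph{long} otherwise. It is \emph{oblique} if it is neither a row nor a column. For a function $w$ on points we write $w(I):=\sum_{z\in I}w(z)$.

For $z\notin\ell$, let $D(z,\ell)$ be the set of points $a\ne z$ such that the line $za$ contains a point of $\ell$. Also put
\[ \kappa(z):=\frac6{\pi^2}\cdot\frac{x(z)}n\le0.61. \]

\begin{lem}[Lattice point estimates]\label{lattice}
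Let $z$ be a point.
\begin{itemize}
\item[(i)] If $z\notin\ell$, then $\sum_{b\in\ell}1/h(zb)\le L$. In particular $\#D(z,\ell)\le nL$.
\item[(ii)] If $z'\neq z$, then $\sum_{b\notin zz'}1/(h(zb)h(z'b))\le L$.
\item[(iii)] The number of unordered pairs of points which lie strictly to the left of $z$ and are collinear with $z$ is at most $\kappa(z)n^2\log n+O(n^2)$.
\end{itemize}
\end{lem}

We need two standard tail bounds.

\begin{lem}[Concentration]\label{conc}
Let $X_1,\dots,X_T$ be adapted to a filtration $(\mathcal F_t)$, and let $\lambda>0$.
\begin{itemize}
\item[(i)] If $0\le X_t\le B$ and $\sum_t\E(X_t|\mathcal F_{t-1})\le\mu$ always, then $\PR(\sum_tX_t\ge\lambda)\le e^{(2\mu-\lambda)/B}$.
\item[(ii)] If $|X_t|\le B$, $\E(X_t|\mathcal F_{t-1})=0$ and $\sum_t\E(X_t^2|\mathcal F_{t-1})\le V$ always, then
\[ \PR\Big(\Big|\sum_tX_t\Big|\ge\lambda\Big)\le2\exp\Big(-\frac{\lambda^2}{2V+2B\lambda}\Big). \]
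\end{itemize}
\end{lem}

\begin{proof}
Part (i) follows from Markov's inequality applied to $\exp(\sum_tX_t/B)$, since $e^u\le1+2u$ on $[0,1]$. Part (ii) is Freedman's inequality \cite{Fre}.
\end{proof}

Finally, if $0\le y_i\le B$ and $\sum_iy_i\ge\lambda\ge kB$, then choosing the indices one at a time gives
\begin{equation}\label{tuples}
\sum_{i_1,\dots,i_k\text{ distinct}}y_{i_1}\cdots y_{i_k}\ge(\lambda-kB)^k.
\end{equation}

\section{Using an absorber}\label{sec:reduce}

The first $n-4m$ columns are called \emph{ordinary}. Let $Y$ be the set of the next $2m$ columns and $Z$ the set of the last $2m$. We shall choose a set $X$ of $3m$ rows, and the other rows are then called \emph{ordinary}. The \emph{tail} of an ordinary row is its intersection with the columns in $Z$.

\begin{thm}[Existence of an absorber and a weight]\label{absorber}
For large $n$ there are a set $X$ of $3m$ rows, a set $A\subset(Y\cup Z)\times X$, and a function $w$ on points with the following properties.
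\begin{itemize}
\item[(A1)] For every $Z'\subset Z$ of size $m$, some $3m$ points of $A$ occupy all the rows in $X$ and all the columns in $Y\cup Z'$.
\item[(A2)] No oblique line contains three points of $A$, and no short oblique line contains two.
\item[(A3)] We have $\#(A\cap D(z,\ell))\le L^2$ whenever $z\notin\ell$.
\item[(W1)] We have $0\le w\le(1+2\eta)/n$, and $w$ vanishes on the rows in $X$ and the columns in $Y$.
\item[(W2)] Each ordinary row and each ordinary column has weight $1$, and each tail has weight $m/(n-3m)$. Every other line has weight at most $1-\eta/2$.
\item[(W3)] Suppose that $w(z)>0$. Then no oblique line through $z$ contains two points of $A$, and no short oblique line through $z$ contains one. Moreover, the set
\[ E(z):=\{b\ne z:\ zb\text{ is oblique and meets }A\} \]
has weight at most $2n^{-\eta/2}$.
\end{itemize}
\end{thm}

Given these data, call a subset $S$ of the support of $w$ \emph{good} if it meets every ordinary row and every ordinary column, no short line contains two points of $S$, and no long line contains three points of $S\cup A$.

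\begin{thm}[Covering the ordinary lines]\label{cover}
Let $X,A,w$ be as in Theorem \ref{absorber}. For large $n$ there are at least $n^{(1-3/\pi^2-9\eta)n}$ good sets.
\end{thm}

Let us deduce Theorem \ref{riders}. That theorem becomes stronger as $H$ increases, so our lower bound on $H$ is harmless. A good set $S$ has one point in each ordinary row, so $\#S=n-3m$. Exactly $n-4m$ of its points are in ordinary columns. It therefore occupies $m$ columns of $Z$ and leaves a set $Z'$ of $m$ such columns empty.

Add to $S$ the $3m$ points given by (A1). The resulting set has one point in every row and column. By goodness, (A2) and (W3), it has at most one point on each short oblique line and at most two on each long line. It determines $S$, which is its intersection with the ordinary rows. Since $\eta$ is arbitrarily small, Theorem \ref{riders} follows.

We prove Theorem \ref{cover} first, and construct $A$ and $w$ afterwards.

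\section{Sweeping the board}\label{sec:sweep}

\subsection{Heuristic discussion}

Suppose that the points to the left of $z$ were selected independently, each with probability $1/n$. By Lemma \ref{lattice}(iii), the expected number of selected pairs collinear with $z$ would be at most about $\kappa(z)\log n$. We thus expect $z$ to remain usable with probability about $n^{-\kappa(z)}$, and to have weight about $n^{-1+\kappa(z)}$ if it does. Since $6/\pi^2<1$, each column should offer a power of $n$ usable points, and the total weight on a line should be concentrated.

The order matters here. If $z$ had selected points on both sides, pairs separated by $z$ would also have to be counted.

\subsection{Definition of the process}

For the rest of the proof of Theorem \ref{cover}, weights and probabilities are assigned only to points in the support of $w$. Divide the support into \emph{cells} $\Gamma_1,\dots,\Gamma_T$. These are its intersections with the ordinary columns, from left to right, followed by its intersections with the tails, in a fixed order. A point is \emph{later} at step $t$ if it lies in $\Gamma_s$ for some $s>t$. The row or column containing the whole of the $t$th column or tail will be called the \emph{carrier} of $\Gamma_t$. It contains no later point.

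Start with $S_0=\emptyset$ and $W_0=w$. If $\Gamma_t$ comes from a tail whose row already meets $S_{t-1}$, then step $t$ is \emph{idle}: nothing changes, and we put $\pi(b)=0$ for $b\in\Gamma_t$. Otherwise put
\[ \pi(b):=W_{t-1}(b)/W_{t-1}(\Gamma_t)\qquad(b\in\Gamma_t), \]
choose $b_t\in\Gamma_t$ with distribution $\pi$, and let $S_t:=S_{t-1}\cup\{b_t\}$.

A line is \emph{active} at step $t$ if it is short or meets $S_{t-1}\cup A$. A point $b\in\Gamma_t$ \emph{blocks} a later point $z$ if $bz$ is active. For later points $z$, put
\begin{equation}\label{update}
P_t(z):=\sum_{\substack{b\in\Gamma_t\\ b\text{ blocks }z}}\pi(b),\qquad
W_t(z):=\frac{1_{b_t\text{ does not block }z}}{1-P_t(z)}\,W_{t-1}(z).
\end{equation}
We put $P_t(z)=0$ if $z$ is not later. If all $T$ steps can be performed, then $S_T$ is good. Indeed, blocking excludes pairs on short lines and collinear triples with at least two points in $S_T$, while (A2) and (W3) exclude the remaining triples on long lines.

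A choice made on an active line affects all the later points of that line at once, so we treat this effect separately. Fix a line $\ell$. Put $u_t:=\pi(\Gamma_t\cap\ell)$ if $\ell$ is active at step $t$ and is not the carrier of $\Gamma_t$, and $u_t:=0$ otherwise. In the first case, say that $\ell$ \emph{closes} at step $t$ if $b_t\in\ell$. All later points of $\ell$ then have weight zero. Put
\[ q_t:=\prod_{s\le t}(1-u_s). \]
For $z\in\ell$, let $U_0(z):=w(z)$. Let $U_t(z):=q_tW_t(z)$ if $z$ is later at step $t$ and $\ell$ has not closed at or before that step, and let $U_t(z):=U_{t-1}(z)$ otherwise. The dependence of $u_t,q_t,U_t$ on $\ell$ is usually suppressed.

\subsection{The stopping rule}

For distinct points $z,z'$, a \emph{crossing pair} is an ordered pair $(a,a')$ of distinct points off the line $zz'$ such that the lines $za$ and $z'a'$ have a point of $[n]^2$ in common. Let $F_t(z)$ be the contribution to $\sum_{s\le t}P_s(z)$ from points $b\in E(z)$. Let $G_t(z)$ be the contribution from points $b\in\Gamma_s$ for which $bz$ is long and meets $S_{s-1}$.

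We stop the process as soon as one of the following conditions fails at a time $t$.
\begin{itemize}
\item[(C1)] For each line $\ell$ we have $|U_t(\ell)-w(\ell)|\le n^{-1/7}$. If $\ell$ is an ordinary row with tail $I$, then also $|U_t(I)-w(I)|\le n^{-1/7}$.
\item[(C2)] We have $\#(S_t\cap D(z,\ell))\le L^2$ whenever $z\notin\ell$.
\item[(C3)] For all distinct $z,z'$, the set $S_t$ contains at most $L^3$ crossing pairs.
\item[(C4)] We have $F_t(z)\le n^{-\eta/3}$ for all $z$.
\item[(C5)] We have $G_t(z)\le(\kappa(z)+6\eta)\log n$ for all $z$.
\end{itemize}
All five hold at time $0$. After stopping, all quantities stay constant, and $\pi$ is zero on the cells not reached. Define
\[
g(\ell):=\begin{cases}
\eta\log n+1&\text{if $\ell$ is a row},\\
\log(3/\eta)&\text{if $\ell$ is any other short line},\\
4/h(\ell)+2n^{-1/7}&\text{if $\ell$ is long}.
\end{cases}
\]

\begin{lem}\label{conseq}
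If the process has not stopped before step $t$, then that step is well defined, and the following hold.
\begin{itemize}
\item[(a)] Unless the step is idle, $W_{t-1}(\Gamma_t)=1+O(n^{-1/8})$.
\item[(b)] For every line $\ell$ we have $\sum_{s\le t}u_s\le g(\ell)$.
\item[(c)] If $z$ lies in $\Gamma_t$ or is later, then $W_{t-1}(z)\le n^{-1+\kappa(z)+8\eta}\le n^{-1/3}$.
\item[(d)] A point $b\in\Gamma_t$ blocks at most $3L^2$ points on any line not containing $b$. Moreover $P_t(z)\le n^{-1/4}$ and $\sum_{s\le t}P_s(z)\le\log n$ for every $z$.
\end{itemize}
\end{lem}

\begin{proof}
We use induction on $t$. For an ordinary column all the $u_s$ vanish, so (C1) gives (a) for column cells, with the better error $O(n^{-1/7})$.

Suppose that $\ell$ has not closed before step $t$. Then
\begin{equation}\label{telescoping}
1-q_t=\sum_{s\le t}q_{s-1}u_s=\sum_{s\le t:\ u_s>0}\frac{U_{t-1}(\Gamma_s\cap\ell)}{W_{s-1}(\Gamma_s)}.
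\end{equation}
If $\ell$ is an ordinary row, only column cells occur in this sum. By (C1) and (W2),
\[ q_t\ge\frac m{n-3m}-O(n^{-1/7})\ge\tfrac12n^{-\eta}. \]
Once all ordinary columns have been treated, we have in fact $q_t=m/(n-3m)+O(n^{-1/7})$. If $\Gamma_t$ comes from the tail of $\ell$, then $q_t=q_{t-1}$ and
\[ W_{t-1}(\Gamma_t)=U_{t-1}(\Gamma_t)/q_t=1+O(n^{\eta-1/7}). \]
This completes (a). For lines other than ordinary rows and columns, \eqref{telescoping} now gives
\[ 1-q_t\le(1+O(n^{-1/8}))(w(\ell)+n^{-1/7}), \]
where $w(\ell)\le\min(1-\eta/2,\,3/h(\ell))$. Since $\sum_{s\le t}u_s\le-\log q_t$, we obtain (b) in every case. If $\ell$ closed at an earlier step, then $u_s$ has vanished since, and (b) holds by induction.

The row through $z$ contributes at most $\eta\log n+1$ to $\sum_{s<t}P_s(z)$, and the other short lines contribute $O(1)$. By (C4) and (C5),
\[ \sum_{s<t}P_s(z)\le(\kappa(z)+7\eta)\log n+O(1). \]
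Each summand is at most $n^{-1/4}$, so (c) follows from \eqref{update} and (W1).

If a point lies outside $S_{t-1}\cup A$ and off a line $\ell$, then at most $O(1)+2L^2\le 3L^2$ active lines join it to points of $\ell$, by (A3) and (C2). This gives the first claim of (d). Applied to a later point $z$ and the carrier of $\Gamma_t$, it shows that $z$ has at most $3L^2$ blockers. Each has probability at most $2n^{-1/3}$, and the rest of (d) follows.
\end{proof}

\begin{thm}[The sweep succeeds]\label{success}
With probability $1-o(1)$, conditions \textup{(C1)--(C5)} hold at all times $t\le T$.
\end{thm}

This implies Theorem \ref{cover}. With probability $1-o(1)$ the process produces a good set. By Lemma \ref{conseq}(a) and (c), it produces any particular good set with probability at most
\[ \prod_{x\le n-4m}2n^{-1+6x/(\pi^2n)+8\eta}=n^{-(1-3/\pi^2-8\eta+o(1))n}, \]
and the required lower bound on the number of good sets follows.

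\section{Proof that the sweep succeeds}\label{sec:proof}

We show that each condition fails for the stopped process with probability $o(1)$. Lemma \ref{conseq} is available at every step that is performed.

\subsection{Weights on a line}

Fix a line $\ell$. Let $I$ be $\ell$ itself, or its tail if $\ell$ is an ordinary row. Each $U_t(z)$ is a martingale. To see this, suppose that $z$ is later and that $\ell$ has not closed before step $t$. If $\ell$ closes at this step, the increment is zero. Conditionally on its not closing, $z$ is unblocked with probability $(1-P_t(z))/(1-u_t)$. In that event $U_{t-1}(z)$ is multiplied by the reciprocal of this probability, and otherwise it is replaced by zero.

Let $c_t(z)\in[0,1]$ be determined before $b_t$ is chosen, and consider the martingale
\[ M_t:=\sum_{s\le t}\sum_{z\in I}c_s(z)\big(U_s(z)-U_{s-1}(z)\big). \]
While $\ell$ remains unclosed, its increment is $\overline K-K$, where
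\[ K:=\sum_{\substack{z\in I\\ b_t\text{ blocks }z}}\frac{c_t(z)q_tW_{t-1}(z)}{1-P_t(z)} \]
and $\overline K$ is the mean of $K$ conditionally on the past and on $\ell$ not closing. A choice which does not close $\ell$ either lies off $\ell$ or blocks no point of $\ell$. Hence $0\le K\le B:=6L^2n^{-1/3}$ for such a choice. Thus the increments of $M$ are bounded by $B$, and their conditional variances up to time $t$ have sum at most $2BV_t$, where
\[ V_t:=\sum_{s\le t}\sum_{z\in I}P_s(z)U_{s-1}(z). \]

Let $M'$ be the martingale with $c_t(z)=1$, so that $M'_t=U_t(I)-w(I)$. Let $M''$ be the martingale with $c_t(z)=1-(\log n)^{-1}\sum_{s\le t}P_s(z)$. Summation by parts gives
\[ M''_t\ge V_t/\log n-w(I). \]
Stop both martingales when either first exceeds $n^{-1/7}$ in absolute value. If this has not happened before step $t$, then $U_{t-1}(I)\le2$ and $V_{t-1}\le2\log n$, so $V_t\le3\log n$. By Lemma \ref{conc}(ii), it happens with probability at most
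\[ 4\exp\Big(-\frac{n^{-2/7}}{12B\log n+2B}\Big)\le\exp(-n^{1/21-o(1)}). \]
A union bound over $\ell$ and $I$ disposes of (C1).

\subsection{Joint moments}

Let $S$ be the final selected set of the stopped process.

\begin{lem}\label{moments}
Let $z_1,\dots,z_k$ be distinct points in the support of $w$, with $k=O(\log n)$. For each $i$ let $\zeta_i$ be a prescribed one of the two variables $\pi(z_i)$ and $1_S(z_i)$. Then
\[ \E\prod_{i=1}^k\zeta_i\le2\prod_{i=1}^kw(z_i)\theta_i,\qquad\theta_i:=\exp\Big(2\sum_{\ell\in\mathcal L_i}g(\ell)\Big), \]
where $\mathcal L_i$ is the set of distinct lines $z_iz_j$ with $j<i$.
\end{lem}

\begin{proof}
Let $\Pi_t$ be the product whose $i$th factor is $\zeta_i$ if the cell of $z_i$ has been treated by time $t$, and the current weight of $z_i$ otherwise. Then $\Pi_0=\prod_iw(z_i)$ and $\Pi_T\ge\prod_i\zeta_i$. An idle step does not increase the product.

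Consider a non-idle step whose cell contains some $z_i$. The conditional expectation of the product of the corresponding $\zeta_i$ is at most the product of the corresponding $\pi(z_i)$, since only one point is chosen. By Lemma \ref{conseq}(a) and (d), the step multiplies $\Pi_{t-1}$ by at most $1+O(kn^{-1/8})$ in conditional expectation. There are at most $k$ such steps.

At any other non-idle step, let $B_i$ be the set of blockers of $z_i$, taken to be empty if $z_i$ is not later. Put $r_t:=\sum_i\pi(B_i\cap\bigcup_{j<i}B_j)$. The expected multiplier is
\[ \frac{1-\pi(\bigcup_iB_i)}{\prod_i(1-P_t(z_i))}\le\frac{1-\sum_iP_t(z_i)+r_t}{1-\sum_iP_t(z_i)}\le e^{2r_t}. \]
Put $r_t=0$ at all remaining steps. As $r_t$ is determined before $b_t$ is chosen, we deduce that
\[ \E\,\Pi_T\exp\Big(-2\sum_tr_t\Big)\le(1+o(1))\Pi_0. \]
It is therefore enough to show that, in every outcome,
\begin{equation}\label{rsum}
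\sum_tr_t\le\sum_i\sum_{\ell\in\mathcal L_i}g(\ell)+o(1).
\end{equation}

The common blockers of $z_i$ and $z_j$ which lie on $z_iz_j$ account for at most the double sum, by Lemma \ref{conseq}(b). Now consider common blockers $b$ off this line. By (C4), those in $E(z_i)\cup E(z_j)$ have total $\pi$-weight $O(n^{-\eta/3})$ over all steps. For any other $b$, each of $bz_i$ and $bz_j$ is short or contains a previously selected point.

If one of these two lines is short, (C2) leaves $O(L^2)$ possibilities for $b$. If neither is short, the two selected points form a crossing pair, and this pair determines $b$. Then (C3) leaves at most $L^3$ possibilities. In both cases we use the condition just before the last step performed. Each pair $i,j$ therefore contributes a further $O(n^{-\eta/3}+L^3n^{-1/3})$, and \eqref{rsum} follows.
\end{proof}

There are $O(h)$ directions of height $h$, so the reciprocals of the heights of $k$ distinct lines through a point have sum $O(\sqrt k)$. Consequently
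\begin{equation}\label{theta}
\theta_i\le e^{O(\sqrt{\log n})}\ \text{ if $\mathcal L_i$ contains no row},\qquad \theta_i\le n^{2\eta+o(1)}\ \text{ always}.
\end{equation}
Since $S$ never contains two points of a row, we have in particular
\begin{equation}\label{spread}
\PR(z_1,\dots,z_k\in S)\le(L^{1/2}/n)^k
\end{equation}
for any $k=O(\log n)$ distinct points.

\subsection{The remaining conditions}

From now on let $k:=\lceil(10/\eta)\log n\rceil$. The quantities in (C2)--(C5) increase with $t$, so we need only examine their final values. For each choice of the points and lines involved, we shall bound the probability of failure by $O(n^{-10})$. There are $O(n^6)$ choices in all.

For (C2), Lemma \ref{lattice}(i) and \eqref{spread} show that the expected number of ordered $k$-tuples of distinct points of $S\cap D(z,\ell)$ is at most $L^{3k/2}$. If (C2) fails there are at least $(L^2/2)^k$ of them, so Markov's inequality applies.

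For (C3), we may assume that $S$ satisfies (C2). By Lemma \ref{lattice}(ii), there are at most $n^2L$ crossing pairs for given $z,z'$. If $(a,a')$ is one, then $a'\in D(z',za)$ and $a\in D(z,z'a')$. Hence each point lies in at most $2L^2$ crossing pairs within $S$. If (C3) fails, $S$ therefore contains at least $(L^3-4kL^2)^k$ ordered $k$-tuples of disjoint crossing pairs. By \eqref{spread} the expected number is at most $L^{2k}$, and we apply Markov's inequality again.

For (C4), we sum Lemma \ref{moments}, with $\zeta_i=\pi(z_i)$, over $k$-tuples of distinct points of $E(z)$. By (A3), each row contains at most $L^2$ points of $E(z)$. Thus (W3) and \eqref{theta} give, for any $z_1,\dots,z_{i-1}$,
\[ \sum_{z_i}w(z_i)\theta_i\le n^{-\eta/2+o(1)}+kL^2n^{-1+2\eta+o(1)}=n^{-\eta/2+o(1)}. \]
The expected sum of $\prod_i\pi(z_i)$ is therefore at most $2(n^{-\eta/2+o(1)})^k$. If (C4) fails, this sum is at least $(n^{-\eta/3}/2)^k$ by \eqref{tuples}, which gives the required bound.

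Condition (C5) is the one for which the constant matters. Fix $z$, and let $G_\ell$ be the contribution to $G_T(z)$ from a long line $\ell$ through $z$. Then
\[ G_\ell\le g(\ell)\le\frac5H,\qquad G_\ell\le\sum_{(a,b)}1_S(a)\pi(b). \]
The sum is over $a,b\in\ell$ such that the cells of $a,b,z$ are distinct and occur in that order.

As $\ell$ varies, there are at most $\kappa(z)n^2\log n+O(n^2)$ such pairs $(a,b)$. Those lying to the left of $z$ are counted by Lemma \ref{lattice}(iii). Any other pair has a point in a column of $Z$ not containing $z$, and Lemma \ref{lattice}(i) bounds the number of these by $2mnL=o(n^2)$.

Now apply Lemma \ref{moments} to $a_1,b_1,\dots,a_k,b_k$, where the $k$ pairs lie on distinct lines through $z$. Fix the first $j-1$ pairs. Call $(a_j,b_j)$ \emph{exceptional} if one of its points is joined to a point of an earlier pair by a line of height at most $n^{1/10}$. Such a line misses $z$, and there are $O(kn^{1/5})$ possibilities for it. By Lemma \ref{lattice}(i), there are $O(kn^{6/5}L)$ exceptional pairs. In view of \eqref{theta}, they contribute
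\[ n^{-4/5+4\eta+o(1)}=o(1) \]
to the sum of $w(a_j)w(b_j)\theta_{2j-1}\theta_{2j}$.

For every other pair, all lines except $a_jb_j$ contribute $o(1)$ in total to the exponents, and so $\theta_{2j-1}\theta_{2j}\le e^{10/H+o(1)}$. The whole sum over $(a_j,b_j)$ is thus at most
\[ e^{10/H+o(1)}(1+2\eta)^2\kappa(z)\log n+O(1)\le(\kappa(z)+4\eta)\log n. \]
It follows that
\[ \E\sum_{\ell_1,\dots,\ell_k\text{ distinct}}G_{\ell_1}\cdots G_{\ell_k}\le2\big((\kappa(z)+4\eta)\log n\big)^k. \]
Our choice of $H$ ensures that $5k/H\le\eta\log n$. By \eqref{tuples}, condition (C5) therefore fails at $z$ with probability at most
\[ 2\Big(\frac{\kappa(z)+4\eta}{\kappa(z)+5\eta}\Big)^k\le2(1-\eta)^k\le2n^{-10}. \]
This proves Theorem \ref{success}, and with it Theorem \ref{cover}.

\section{Construction of the absorber and the weight}\label{sec:absorber}

We now prove Theorem \ref{absorber}. We use the following result of Montgomery \cite[Lemma 10.7]{Mon}.

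\begin{lem}[Robustly matchable graphs]\label{template}
For all large $m$ there is a bipartite graph of maximum degree at most $40$, with vertex classes $X_0$ and $Y\sqcup Z$, where $\#X_0=3m$ and $\#Y=\#Z=2m$, having the following property. For every $Z'\subset Z$ of size $m$, there is a perfect matching between $X_0$ and $Y\cup Z'$.
\end{lem}

\subsection{The absorber}

Identify $Y$ and $Z$ with our sets of columns, and start with $A=\emptyset$. We assign distinct rows to the vertices of $X_0$, one at a time. When a vertex receives the row $r$, we add to $A$ the points $(c,r)$ for all its neighbours $c$. Property (A1) will then be automatic.

For the current set $A$, define
\[ f(z):=\sum_{a}\frac1{h(za)}+\#\big\{\{a,a'\}:\ a\ne a',\ za=za'\big\}, \]
where $a,a'$ range over the points of $A\setminus\{z\}$ joined to $z$ by oblique lines. Call $z$ \emph{spoiled} if $f(z)>n^{-\eta/2}$. At each stage we choose $r$ uniformly from those unused rows for which none of the new points is spoiled. This guarantees (A2).

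We abandon the construction if (A3) fails, or if
\begin{equation}\label{fsum}
\sum_{z\in I}f(z)\le L^3n^{-\eta}\,\#I
\end{equation}
fails for some set $I$ which is a row, a column, or the intersection of a row with the columns in $Z$. While \eqref{fsum} holds, only a proportion $o(1)$ of each such $I$ is spoiled. In particular, at least $n/2$ rows are available at each stage.

A stage adds at most $40$ points to $A\cap D(z,\ell)$. Each column is involved in at most $40$ stages, so the conditional means of these increments have sum at most $80\,\#D(z,\ell)/n\le80L$. By Lemma \ref{conc}(i) and a union bound, (A3) fails with probability $o(1)$.

Next let $I$ be as above, and let $\ell$ be the row or column containing it. A new point $a\in\ell$ leaves $f$ unchanged on $I$. A new point $a\notin\ell$ raises $\sum_{z\in I}f(z)$ by at most $L+L^2$, by Lemma \ref{lattice}(i) and (A3). Two points added at the same stage are not on a common oblique line, so one stage raises the sum by at most $80L^2$.

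For the mean, fix a point $z$ and a column $c$. The same two estimates show that the increase in $f(z)$ caused by adding $(c,r)$, summed over all $r$, is at most $L+L^2$. Hence the conditional means of the increments of $\sum_{z\in I}f(z)$ have sum at most
\[ 3m\cdot\frac2n\cdot80L^2\,\#I\le480L^2n^{-\eta}\,\#I. \]
Since $n^{-\eta}\#I\ge n^{1-2\eta}$, Lemma \ref{conc}(i) shows that \eqref{fsum} also fails with probability $o(1)$. We may therefore fix a completed choice of $X$ and $A$ satisfying (A1)--(A3) and \eqref{fsum}.

\subsection{The weight}

We support $w$ on unspoiled points. Then (W3) will follow from (W1), since $\#E(z)\le nf(z)$.

In each tail, share the weight $m/(n-3m)$ equally among the unspoiled points. Each receives $(1/2+o(1))/n$.

Let $\mathcal G$ be the bipartite graph between ordinary rows and ordinary columns whose edges are the unspoiled points. All its degrees are $(1-o(1))n$. We need edge weights with sum $1$ at every column and sum $(n-4m)/(n-3m)$ at every row. These two prescriptions have the same total.

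Uniform weights would leave no room to spare on the main diagonals, so we perturb them. Let $\sigma(x)=-1$ if $|x-(n+1)/2|<n/4$, and $\sigma(x)=1$ otherwise. Begin by giving the edge $(x,y)$ the weight $(1-\eta\sigma(x)\sigma(y))/n$. All row and column sums are then $1+o(1)$. After multiplying by a suitable factor $1-o(1)$, each row $r$ and column $c$ falls short of its prescribed sum by amounts $d_r,d_c\ge0$ which are uniformly $o(1)$. Put $d:=\sum_rd_r=\sum_cd_c=o(n)$.

If $d>0$, then for each $r$ and $c$ divide the amount $d_rd_c/d$ equally among the walks of length three from $r$ to $c$ in $\mathcal G$. There are at least $n^2/2$ such walks. Add each share to the first and third edges of its walk, and subtract it from the second. This gives exactly the prescribed sums. The weight of an edge $rc$ changes by $O((d_r+d_c)/n+d/n^2)=o(1/n)$, and so remains positive.

We have now defined $w$, and uniformly over all points
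\begin{equation}\label{wbound}
0\le w(x,y)\le\frac{1-\eta\sigma(x)\sigma(y)+o(1)}n.
\end{equation}
This gives (W1). Only the last assertion of (W2) is still to be checked. A column in $Z$ has weight at most $1/2+o(1)$, and a line of height at least $2$ has weight at most $1/2+\eta+o(1)$. The diagonal $y=x+j$ has $n-|j|$ points, and $\sigma(x)\sigma(y)=-1$ for at most $2|j|$ of them. By \eqref{wbound}, its weight is at most
\[ \frac{(1-\eta)(n-|j|)+4\eta|j|}n+o(1)\le1-\eta+o(1). \]
The diagonals of slope $-1$ are handled in the same way, because $\sigma(n+1-y)=\sigma(y)$. Theorem \ref{absorber} follows.

\section{Verification of the lattice point estimates}\label{sec:lattice}

Finally we prove Lemma \ref{lattice}. Write $|v|$ for the maximum norm, and $\tau$ for the largest number of integer divisors of a nonzero integer of absolute value at most $2n^2$. The divisor bound gives $\tau\le L^{1/2}$ for large $n$.

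For (i), let $v$ be a primitive direction vector of $\ell$. The integer $\Delta:=\det(v,b-z)$ is independent of $b\in\ell$, and $0<|\Delta|\le2n^2$. If $v'$ is the primitive vector pointing from $z$ to $b$, then $\det(v,v')$ divides $\Delta$. Distinct points $b$ give distinct vectors $v'$.

The integer vectors $v'$ with a given value of $\det(v,v')$ form a progression with difference $v$. At most $2R/|v|+1$ of them satisfy $|v'|\le R$. Summing over dyadic ranges, we obtain both
\begin{equation}\label{dyadic}
\sum_{b\in\ell}\frac1{h(zb)}\ll\tau\log n\qquad\text{and}\qquad
\sum_{\substack{b\in\ell\\h(zb)\ge h(\ell)}}\frac1{h(zb)}\ll\frac{\tau\log n}{h(\ell)}.
\end{equation}
The first bound proves (i).

For (ii), it suffices by symmetry to treat the terms with $h(z'b)\le h(zb)$. Group them according to the line $\ell=z'b$, which misses $z$. By the second bound in \eqref{dyadic}, their sum is
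\[ \ll\tau\log n\sum_{\ell\ni z'}\frac1{h(\ell)^2}\ll\tau\log^2n=o(L). \]

For (iii), let $a$ be the point of the pair which is farther from $z$. The number of lattice points strictly between $a$ and $z$ is less than the greatest common divisor of the coordinates of $a-z$. That divisor equals the sum of $\varphi(d)$ over all $d\ge1$ with $a\equiv z\pmod d$. The number of pairs is therefore at most
\[ \sum_{d\le n}\varphi(d)\,\frac{x(z)}d\Big(\frac nd+1\Big)=\frac6{\pi^2}x(z)\,n\log n+O(n^2), \]
where we used $\sum_{d\le n}\varphi(d)/d^2=\frac6{\pi^2}\log n+O(1)$. Lemma \ref{lattice} is proved, and so are Theorems \ref{main} and \ref{riders}.

\end{document}
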